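\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\tRe}{\textup{Re}\,}
\newcommand{\tIm}{\textup{Im}\,}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\s}{\mathbf s}
\newcommand{\ee}{\mathbf e}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The fourth moment with a power saving]{The fourth moment of quadratic Dirichlet $L$-functions with a power saving}
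\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the fourth moment of quadratic Dirichlet $L$-functions at the central point, unconditionally and with a power saving in the error term. This gives the full main term conjectured by Conrey, Farmer, Keating, Rubinstein and Snaith. Earlier asymptotics save only a power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and statement of results}
Let $\chi_{8d}$ be the Kronecker symbol $\left(\frac{8d}{\cdot}\right)$, and let a star restrict a sum over $d$ to odd positive squarefree integers. Refining a conjecture of Keating and Snaith \cite{KS}, Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted that
\[
M(k):=\sumstar_{8d<X}L(1/2,\chi_{8d})^k=XP_k(\log X)+O(X^{1-\delta})
\]
for an explicit polynomial $P_k$ of degree $k(k+1)/2$. This is due to Jutila \cite{Jutila} for $k=1$ and to Soundararajan \cite{S} for $k=2,3$.

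The next case is a moment of degree four, as is the second moment of the quadratic twists of a modular form. For such moments, Poisson summation and the functional equations leave the lengths of the critical sums unchanged. Heath-Brown \cite{HB} proved that $M(4)\ll X^{1+\epsilon}$. On GRH, the leading term was found by Soundararajan and Young \cite{SY} for modular forms and by Shen \cite{Shen} for $M(4)$. Li \cite{Li} removed GRH from the first of these results. Shen and Stucky \cite{SS} developed his method to obtain four of the eleven coefficients of $P_4$. The error term in Li's theorem has recently been reduced to $O(X)$ \cite{Mixed}, and the factor $X^\epsilon$ has been removed from the quadratic large sieve on dyadic intervals \cite{Dyadic}. None of this work finds power cancellation in the critical range. More is known over function fields \cite{Florea,BDPW,MPPR}.

\begin{thm}\label{thm:main}
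There is an absolute constant $\delta>0$ such that
\[
\sumstar_{8d<X}L(1/2,\chi_{8d})^4=XP_4(\log X)+O(X^{1-\delta}),
\]
where $P_4$ is the polynomial of degree $10$ predicted in \cite{CFKRS}.
\end{thm}

We derive this from a version with shifts. Put
\[
\xi(s,d)=(8d/\pi)^{s/2}\,\Gamma(\tfrac14+\tfrac s2)\,L(\tfrac12+s,\chi_{8d}),
\]
which is even in $s$. Let $T(s_1,\dots,s_4)$ be the meromorphic continuation of
\[
\frac4{\pi^2}\sum_{\substack{n=n_1n_2n_3n_4\\ \text{an odd square}}}\ \prod_{i}n_i^{-1/2-s_i}\prod_{p\mid n}\frac p{p+1}.
\]
Throughout, $\ee=(\varepsilon_1,\dots,\varepsilon_4)$ runs over $\{\pm1\}^4$.

\begin{thm}\label{thm:shift}
There is an absolute constant $\delta>0$ with the following property. Let $\Omega$ be smooth and supported in $[1/2,2]$, with Mellin transform $\tilde\Omega$. Then, uniformly for $|s_i|\le1/200$,
\begin{multline}\label{eqn:shift}
\sumstar_d\Omega\Big(\frac{8d}X\Big)\prod_{i=1}^4\xi(s_i,d)
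=\frac X8\sum_{\ee}\tilde\Omega\Big(1+\frac{\ee\cdot\s}2\Big)T(\varepsilon_1s_1,\dots,\varepsilon_4s_4)\\
\times\prod_{i=1}^4\Big(\frac X\pi\Big)^{\varepsilon_is_i/2}\Gamma\Big(\frac14+\frac{\varepsilon_is_i}2\Big)+O_\Omega(X^{1-\delta}).
\end{multline}
\end{thm}

The poles of the sixteen terms cancel in the sum. Our $\delta$ is very small and we have not computed it. Secondary terms of size about $X^{3/4}$ are expected \cite{DT}. We do not obtain a power saving for the cuspidal moment treated in \cite{Li}, because Proposition \ref{prop:variance} uses the expansion of the divisor function in Ramanujan sums.

\subsection{Rough concept}
This subsection is heuristic and ignores main terms. The critical part of $M(4)/X$ resembles the value at $m=0$ of
\[
\cZ(m)=\frac1{X^2}\sum_{d,n,r\asymp X}\tau(n)\tau(r)\Big(\frac{nr}d\Big)e\Big(\frac{mn\bar r}d\Big),\qquad |m|\ll X.
\]
We want to show that $\cZ(0)\ll X^{-\delta}$. Li inflates the sum over $d$ by prime squares. We also use prime squares, but in the new variable $m$, where they single out $m=0$.

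Our first estimate is $\sum_m|\cZ(m)|^2\ll X^\epsilon$. It comes from Young's large sieve for rational numbers \cite{Young}. If $\E_p$ is the average over primes $p\asymp K$, it gives
\begin{equation}\label{eqn:sketch1}
\cZ(0)=\E_p\sum_{p^2\mid m}\cZ(m)+O\big(X^\epsilon(X/K^3)^{1/2}\big).
\end{equation}

Our second ingredient is a spectral identity of the shape
\begin{equation}\label{eqn:sketch2}
\sum_{p^2\mid m}\cZ(m)\approx\frac{p^3}X\int\lambda_\sigma(p^4)\,d\mu(\sigma),
\end{equation}
where $\mu$ is a measure of bounded mass on $\mathrm{GL}_2$ forms $\sigma$ of level about $p^4/X$. To see where it comes from, recall that a product of two quadratic $L$-functions is a Whittaker coefficient of an Eisenstein series on the double cover of $\mathrm{Sp}_4$, as in Bump, Friedberg and Hoffstein \cite{BFH1}. Then $\cZ(m)$ is essentially the inner product of the $m$th Fourier--Jacobi coefficients of two such series. As in Kohnen and Skoruppa \cite{KoSk}, a sum of these inner products is an integral against a sum over vectors in $\Z^4$. The condition $p^2\mid m$ can be imposed by an operator which depends on the vector only modulo $p^2$, although one would expect the modulus $p^4$. Poisson summation turns this operator into a Hecke operator for Jacobi forms \cite{EZ}. The idea of using square indices was suggested by Jiang's integral for the $L$-function of degree $16$ \cite{Jiang}.

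Now \eqref{eqn:sketch1} needs $K>X^{1/3}$, while the trivial bound in \eqref{eqn:sketch2} needs $K<X^{1/3}$. However, the sum of $\lambda_\sigma(p^4)$ over $p$ cancels for most $\sigma$, by a zero density estimate for symmetric fourth powers. We may therefore take $K$ a little larger than $X^{1/3}$.

We work on the metaplectic group throughout, so that all coprimality conditions are accounted for exactly. Section \ref{sec:prelim} collects the tools, and \S\ref{sec:prop} gives precise versions of the two estimates.

\section{Preliminary results}\label{sec:prelim}
\subsection{Large sieve inequalities}
Let $\chi_D$ be the primitive character attached to $\Q(\sqrt D)$. By Theorem 2 of \cite{HB},
\begin{equation}\label{eqn:HB}
\sum_{0<|D|\le N}|L(\tfrac12+s,\chi_D)|^4\ll\big(N(1+|s|)\big)^{1+\epsilon}\qquad(0\le\tRe s\le\tfrac14).
\end{equation}
Theorem 1.1 of Young \cite{Young} gives
\begin{equation}\label{eqn:Young}
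\sum_{\substack{l\le H\\(l,k)=1}}\ \sum_{\substack{\chi\bmod l\\ \text{primitive}}}\ \sum_{\theta\bmod k}\Big|\sum_{\substack{0<|ab|\le N\\(a,b)=1}}\alpha_{a,b}\,\chi\theta(a)\overline{\chi\theta}(b)\Big|^2\ll(H^2k+N)^{1+\epsilon}\|\alpha\|^2 .
\end{equation}
Young includes a twist $(a/b)^{it}$ and an integral over $t$. These are removed by splitting $a/b$ dyadically and applying Sobolev's inequality. We need a form of \eqref{eqn:Young} for the Ramanujan sum $\fc_l(n)$.

\begin{lem}\label{lem:sieve}
Let $\alpha,\beta$ be supported on the primitive vectors of a plane lattice of covolume one, in discs about the origin of areas $N,N'$. Then
\[
\sum_{l\le H}\Big|\sum_{w,v}\alpha_w\beta_v\,\fc_l(\det(w,v))\Big|\ll\big((H^2+N)(H^2+N')\big)^{1/2+\epsilon}\|\alpha\|\|\beta\|.
\]
\end{lem}

\begin{proof}
Push $\alpha$ and $\beta$ forward to $\mathbb P^1(\Z/l\Z)$. Let $\Pi_l$ be the projection onto the orthogonal complement of the functions which come from proper divisors of $l$. The matrix $\fc_{p^j}(\det(w,v))$ is $p^j\Pi_{p^j}$, minus the constant matrix $1/(p+1)$ when $j=1$. By multiplicativity and Cauchy--Schwarz, it is enough to show that
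\[
\sum_{l\le H}l\,\|\Pi_l\alpha\|^2\ll(H^2+N)^{1+\epsilon}\|\alpha\|^2 .
\]
In a reduced basis the vectors are $(a,b)$ with $|ab|\ll N$. The four vectors with $ab=0$ are estimated trivially. Expand in characters of $a/b$ on the part of $\mathbb P^1(\Z/p^j\Z)$ where $p\nmid ab$. This gives
\[
p^j\|\Pi_{p^j}\alpha\|^2\ll\sum_{\substack{\chi\bmod p^j\\ \text{primitive}}}\Big|\sum\alpha_{a,b}\chi(a)\bar\chi(b)\Big|^2+\frac{1_{j=1}}p\Big|\sum_{p\nmid ab}\alpha_{a,b}\Big|^2+p^j\sum_{\substack{x=(a:b)\bmod p^j\\ p\mid ab}}|\alpha(x)|^2 .
\]
We take the tensor product of these inequalities between positive forms, and write $l=l_0l_1l_2$ according to the three terms.

Fix $l_1$, $l_2$, $a_0=(a,l_2)$ and $b_0=(b,l_2)$. The class of $(a:b)$ modulo $l_2$ corresponds to the unit $(a/a_0)/(b/b_0)$ modulo $k=l_2/a_0b_0$. We detect it by characters $\theta$ and sum over $l_0$ with \eqref{eqn:Young}. Up to the usual $\epsilon$, the result is
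\[
\frac{l_2}{l_1k}\Big(\frac{H^2k}{l_2^2}+\frac N{a_0b_0}\Big)\le\frac{H^2+N}{l_1}
\]
times the sum of $|\alpha_{a,b}|^2$ over the vectors concerned. These satisfy $l_2\mid(ab)^\infty$, so each occurs for $O((H^2+N)^\epsilon)$ values of $l_2$.
\end{proof}

\subsection{Fourier expansions on the metaplectic group}
Let $V$ have the symplectic basis $e_1,e_2,f_2,f_1$ with $\langle e_i,f_i\rangle=1$, and let $G=\mathrm{Sp}(V)$. We use the following subgroups and elements.
\begin{itemize}
\item $P$ is the stabiliser of $\Lambda=\mathrm{span}(e_1,e_2)$, with unipotent radical $N$. The Borel subgroup $B\subset P$ also fixes the line through $e_1$, and has unipotent radical $U$. The long Weyl element is $w_0$.
\item $(t_1,t_2)$ is the diagonal element with $e_i\mapsto t_ie_i$.
\item $n_v(z)$ is the transvection $y\mapsto y+z\langle v,y\rangle v$.
\item $J=\SL_2\ltimes\cH$ is the stabiliser of $e_1$. Here $\SL_2$ acts on $V_0=\mathrm{span}(e_2,f_2)$, and $\cH$ is a Heisenberg group with centre $n_{e_1}$. An element $\eta\in\cH$ sends $w\in V_0$ to $w+\eta(w)e_1$.
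\item $x(b)\in\cH$ is the root element which fixes $f_2$ and sends $e_2$ to $e_2+be_1$.
\end{itemize}
We write $[G]=G(\Q)\backslash G(\A)$, and $\psi$ for the standard character of $\A/\Q$. The height $\|v\|$ of an adelic vector is the product of its local norms.

Our functions $\phi$ are genuine functions on the metaplectic double cover of $G(\A)$. The cover splits canonically over $G(\Q)$, over unipotent subgroups and over $G(\Z_p)$ for odd $p$, and we suppress it in the notation.

For automorphic $\phi$ and $m\in\Q$ put
\[
\phi_m(g)=\int_{\A/\Q}\phi(n_{e_1}(z)g)\psi(-mz)\,dz.
\]
For $m\ne0$, the genuine $L^2$ functions on $[J]$ with central character $\psi(mz)$ form the representation $L^2([\SL_2])\otimes\omega_m$, where $\omega_m$ is the Weil representation of $J$ \cite{Ikeda}. So $\phi_m$ decomposes over the automorphic representations $\sigma$ of the linear group $\SL_2$.

For $m=0$ we have $\phi_0=\sum_{w\in V_0(\Q)}\phi^w$, where $\phi^w(\eta g)=\psi(\eta(w))\phi^w(g)$. The term $w=0$ is the Klingen constant term $\phi_\Kl$. If $w=\gamma^{-1}e_2$ with $\gamma\in\SL_2(\Q)$, then
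\[
\phi^w(g)=\sum_{D\in\Q}W_D(\gamma g).
\]
Here $W_D$ is the coefficient of $\phi$ for the character $\psi_D$ of $U$ with $\psi_D(x(b)n_{e_2}(z))=\psi(b+Dz)$. We write $\phi^w_*$ for the sum over $D\neq0$. The function $W_0$ is a Fourier coefficient of the constant term $\phi_P$.

\subsection{Incomplete Eisenstein series}
Let $Q\geq2$ be at most a sufficiently small power of $X$. We write $A\preceq B$, or $A=O^*(B)$, when $A\ll_\epsilon X^\epsilon Q^{O(1)}B$. We write $A\approx B$ when $A\preceq B\preceq A$. Errors of size $O(X^{-100})$ are called negligible.

Let $q\le Q$ be odd and squarefree, and let $S$ consist of $\infty$ and the primes dividing $2q$. Consider the principal series induced from $\gamma\cdot|t_1|^{s_1}|t_2|^{s_2}$, where $\gamma$ is the genuine character given by the Weil index. Let $f_\s$ be the section which is spherical outside $S$, and at $v\in S$ is supported on $Bw_0U$ with $f_{\s,v}(w_0u)=\alpha_v(u)$. We take $\alpha_p=1_{U(\Z_p)}$ for $p\mid q$, and
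\[
\alpha_2(x(b)n)=\tfrac12\psi(b)\,1_{\frac12\Z_2}(b)\,1_{N(\Z_2)}(n).
\]
We take $\alpha_\infty\in C_c^\infty$ with $\int\alpha_\infty\bar\psi_1=1$.

The local Whittaker function $W_{D,v}(g)=\int f_{\s,v}(w_0ug)\bar\psi_D(u)\,du$ converges absolutely for $\tRe\s=(2\epsilon,\epsilon)$. Taking absolute values there gives
\begin{equation}\label{eqn:Wbound}
W_{D,v}(tk)\ll_\epsilon|t_1^2t_2|_v\max_{i,\pm}|t_i|_v^{\pm3\epsilon}
\end{equation}
for $k$ in the maximal compact subgroup. With the appropriate normalisation of $\gamma$, for $p\notin S$ and $D\in\Z_p\setminus p^2\Z_p$ we have
\begin{equation}\label{eqn:CS}
W_{D,p}(1)=\frac{L_p(\frac12+s_1,\chi_D)L_p(\frac12+s_2,\chi_D)}{\zeta_p(1+2s_1)\zeta_p(1+2s_2)\zeta_p(1+s_1+s_2)\zeta_p(1+s_1-s_2)};
\end{equation}
see \cite{BFH1,BFH2}. Indeed, both sides are polynomials in $p^{s_2-s_1}$ and $p^{-s_2}$ with constant term $1$. Their quotient is bounded on the closed positive chamber, and it is Weyl invariant by the rank one case. So it is $1$.

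Let $h_0\neq0$ be the Mellin transform of a fixed function in $C_c^\infty(\R_+)$. Let $h(\s)$ be the product of $h_0(s_1)h_0(s_2)y_1^{s_1}y_2^{s_2}$, where $y_i=Q^{O(1)}$, and a fixed polynomial which vanishes on $s_i=1/2$ and on $s_1\pm s_2=1$. Put
\[
f_h=\int h(\s)f_\s\,d\s,\qquad E_h(g)=\sum_{\gamma\in B(\Q)\backslash G(\Q)}f_h(\gamma g).
\]
A \emph{packet} is an average $\nu E_h$ of right translates of $E_h$. Here $\nu$ is a measure on $\prod_{v\in S}U(\Q_v)$ of mass $Q^{O(1)}$, supported on elements of size $Q^{O(1)}$.

Let $g=\eta g_0(t,1)k$ with $g_0\in\SL_2(\A)$. For a packet $\phi$, the value $\phi^w(g)$ vanishes unless $tg_0^{-1}w$ is integral outside $S$. We let $n(w)$ be the largest integer prime to $2q$ which divides this vector, and we set $n(0)=0$.

\begin{lem}\label{lem:packet}
Let $\phi$ be a packet.
\begin{enumerate}
\item It has level $Q^{O(1)}$, and its right derivatives of order $j$ are $\ll_jQ^{O(j+1)}$. On its support, $\|g^{-1}v\|\succeq1$ for all nonzero $v\in V(\Q)$.
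\item It is an integral of Eisenstein series over $\tRe\s=0$, and so is tempered. Its constant terms are integrals of unitary Eisenstein series on the Levi subgroups, and have $L^2$ norm $\preceq1$.
\item The trivial representation $\sigma$ does not occur in $\phi_m$ for $m\ne0$.
\item Let $t=1/H$ be real, with $1\preceq H\preceq X$. Then $\phi$ and its right derivatives of bounded order satisfy
\[
\int_{[\SL_2]}\sum_{n(w)=n}|\phi_*^w(g_0(t,1)k)|^2dg_0\preceq(nH)^{-2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the compact support of $f_h$ modulo $B(\Q)U(\A)$. The poles of the intertwining operators in the closed positive chamber lie on $s_i=1/2$ and $s_1\pm s_2=1$, where $h$ vanishes. So (2) follows from Langlands' spectral decomposition, which is given for covers in \cite{MW}.

For (3), unfold the integral of $E_h$ over $[J]$ against a theta series in $\omega_m$. The double cosets correspond to the $B$-orbits of $e_1,e_2,f_2,f_1$. For the first two the stabiliser contains the centre of $J$, so they contribute nothing. For the other two it contains a Borel subgroup of $\SL_2$, whose torus acts on the constant term of the theta series with exponent $1/2$. The integral over this torus evaluates $h$ at $s_1=1/2$ or at $s_2=1/2$, so it vanishes.

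The integral in (4) unfolds to $\sum_{D\neq0}\int|W_D((t,t_2)k'k)|^2|t_2|^{-2}d^\times t_2\,dk'$. Outside $S$, the valuations of $t_2$ are determined by $n$, and $n^2\mid D$. At each place of $S$ we may assume that $t/t_2$ and $Dt_2^2$ are $\preceq1$, by smoothness. Thus $D$ has denominator $Q^{O(1)}$, we have $|D|\preceq H^2$, and $t_2$ lies in a set of measure $\preceq1$. Move the contour to $\tRe\s=(2\epsilon,\epsilon)$. By \eqref{eqn:Wbound} and \eqref{eqn:CS}, the integrand is
\[
\preceq H^{-4}\int|h(\s)|\,|L(\tfrac12+s_1,\chi_D)L(\tfrac12+s_2,\chi_D)|^2|d\s|.
\]
Now sum over $D/n^2$ with \eqref{eqn:HB}.
\end{proof}

For a Schwartz function $\Psi$ on $V(\A)$, let $\Psi_R$ be its dilate by $R$ at the real place, and put
\[
\langle a,b\rangle_{\Psi,R}=R^{-4}\int_{J(\Q)\backslash G(\A)}a(g)\overline{b(g)}\,\Psi_R(g^{-1}e_1)\,dg .
\]
This is an integral over $J(\A)\backslash G(\A)$ of inner products in $L^2([J])$. We write $\|a\|_R^2=\langle a,a\rangle_{\Psi,R}$ when $\Psi$ is the product of a Gaussian of width $X^\epsilon Q^{O(1)}$ and the indicator function of $(2q)^{-O(1)}\hat\Z^4$. Up to a factor $\preceq1$ and negligible tails, this $\Psi$ majorises all test functions used below.

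\begin{lem}\label{lem:mass}
Let $\phi$ be a packet and $1\le R\le X$. Then
\[
\|\phi\|_R^2\preceq1,\qquad\|\phi_0\|_R^2\preceq R^{-2},\qquad\|\phi_\Kl\|_R^2\preceq R^{-3}.
\]
Apart from negligible terms, the values of $m$, $D$ and $n(w)$ which occur are $\preceq R^2$ and have a common denominator $Q^{O(1)}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:packet}(1), the sum of $\Psi_R(g^{-1}u)$ over the nonzero $u$ in a rational subspace of dimension $j$ is $\preceq R^j$. Folding the integral, and using Lemma \ref{lem:packet}(2), we obtain the bounds for $\phi$, for the terms $D=0$ and for $\phi_\Kl$, with $j=4,2,1$ respectively. The terms $D\ne0$ are covered by Lemma \ref{lem:packet}(4).

The ranges of $m$ and $D$ follow from smoothness. Smoothness also gives $\|tg_0^{-1}w\|\preceq1/n(w)$. The plane spanned by $e_1$ and $w$ has height $|t|^{-1}\|g_0^{-1}w\|\succeq1$. Hence $n(w)\preceq|t|^{-2}\preceq R^2$.
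\end{proof}

\section{Main Propositions}\label{sec:prop}
Put $Y=\sqrt X$ and $\mathcal D_2=8\Z_2^\times$. For $p\mid q$, let $\mathcal D_p$ be one of the four cosets of $\Z_p^{\times2}$ in $\Z_p\setminus p^2\Z_p$. We choose test data which select the coefficients $W_D$ with $D\in\mathcal D_p$.

Let $\nu=\prod_{v\in S}\nu_v'*\nu_v''$, where $\nu_v'$ and $\nu''_v$ are compactly supported measures on $\cH(\Q_v)$ and $n_{e_2}(\Q_v)$. Their Fourier transforms are functions of $w\in V_0(\Q_v)$ and of $D\in\Q_v$. Let $\Phi=\prod_v\Phi_v$, with $\Phi_p=1_{\Z_p^4}$ outside $S$.
\begin{itemize}
\item For $p\mid2q$, the functions $\hat\nu_p''$, $\hat\nu_p'$ and $\Phi_p$ are the indicators of $\mathcal D_p$, of $e_2+p^{B_1}\Z_p^2$ and of $\Z_p^\times e_1+p^{B_2}\Z_p^4$.
\item The functions $\hat\nu''_\infty$ and $\hat\nu'_\infty$ are Schwartz approximate identities at $1$ and at $e_2$, of widths $Q^{-1}$ and $Q^{-B_1}$. The function $\Phi_\infty(v)$ is $\Omega(|v|^2)$ times an approximate identity in $v/|v|$, supported within $Q^{-B_2}$ of $e_1$.
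\end{itemize}
Here $B_1$ is a large constant. A constant $A$ is fixed in \S\ref{sec:deg}, and $B_2$ is large in terms of $A$ and $B_1$.

Next we arrange for all main terms to vanish. From now on $\s=(s_1,\dots,s_4)$. Put
\[
\Delta(\s)=\prod_{i}s_i(2s_i-1)\prod_{i\in\{1,3\}}\prod_\pm(s_i\pm s_{i+1})(s_i\pm s_{i+1}-1)\prod_{\ee}(\ee\cdot\s),
\]
and $H_y(\s)=\Delta(\s)\prod_ih_0(s_i)y_i^{s_i}$, where $y_i=Q^{O(1)}$. Let $\mathsf S$ be the operator which replaces $\Phi_2(v)$ by $\Phi_2(2v)$. Expand
\begin{equation}\label{eqn:expand}
H_y(\s)\prod_{\ee}\big(\tfrac14\mathsf S-2^{\ee\cdot\s}\big)=\sum h(s_1,s_2)\,\overline{h'(\bar s_3,\bar s_4)}\,\mathsf S^j
\end{equation}
as a sum of boundedly many terms, with $h,h'$ as in \S\ref{sec:prelim}. Each term gives a triple $(\phi,\phi',\mathsf S^j\Phi)$ with $\phi=\nu E_h$ and $\phi'=E_{h'}$. For $m\in\Q\cap2^A\Z_2$ we define
\[
\cZ(m)=X\sum_{\text{triples}}\langle\phi_m,\phi'_m\rangle_{\mathsf S^j\Phi,Y},
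\]
and we put $\cZ(m)=0$ for other $m$. When discussing one triple we write $\Phi$ for $\mathsf S^j\Phi$.

For odd $p$, let $W_{D,p}$ and $W'_{D,p}$ be the spherical Whittaker functions with parameters $(s_1,s_2)$ and $(\bar s_3,\bar s_4)$. Put
\[
I_p(D)=\int_{U(\Q_p)\backslash G(\Q_p)}W_{D,p}(g)\overline{W'_{D,p}(g)}\,1_{\Z_p^4}(g^{-1}e_1)\,dg .
\]
This is a finite sum over the $(t_1,t_2)$ for which $t_1^{-1}$, $t_1/t_2$ and $Dt_2^2$ lie in $\Z_p$. It vanishes unless $D\in\Z_p$. If $p^2\nmid D$, it is the product of the two expressions \eqref{eqn:CS}. Infinite products of the $I_p(D)$ are understood by analytic continuation. Finally, let $\mathsf T$ replace $X$ by $4X$, and put
\[
\mathsf P=\prod_\ee(\mathsf T-2^{\ee\cdot\s}),\qquad \mathcal L_y(\cF)=\int H_y(\s)\,\mathsf P\cF(\s;X)\,d\s,
\]
with the integral taken over $\tRe\s=(2\epsilon,\epsilon,2\epsilon,\epsilon)$.

\begin{lem}\label{lem:Z0}
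There is a constant $C$ with $|C|\approx1$ such that $C\cZ(0)=\mathcal L_y(\cF_{\mathcal D})+O(X^\epsilon/Q)$, where
\[
\cF_{\mathcal D}(\s;X)=\frac1X\sum_{\substack{D\geq1\\ D\in\mathcal D_p\ (p\mid2q)}}\Omega\Big(\frac DX\Big)D^{(s_1+\dots+s_4)/2}\prod_{p\nmid2q}I_p(D).
\]
\end{lem}

\begin{prop}\label{prop:variance}
We have $\sum_m|\cZ(m)|^2\preceq1$.
\end{prop}

\begin{prop}\label{prop:key}
There is an absolute constant $0<\delta_0\le1/50$ with the following property. Fix $0<\vartheta\le1/30$, let $K=X^{1/3+\vartheta}$, and let $\E_p$ be the average over primes $K<p\le2K$. If $\log Q/\log X$ is small enough in terms of $\vartheta$, then
\[
\E_p\sum_m\frac{\fc_{p^2}(m)}{p^2}\cZ(m)\preceq X^{3\vartheta-\delta_0}+X^{-3\vartheta}.
\]
\end{prop}

The weight $\fc_{p^2}(m)/p^2$ is $1-1/p$ if $p^2\mid m$, is $-1/p$ if $p\,\|\,m$, and vanishes otherwise. A nonzero $m\preceq X$ is divisible by $O(1)$ of the primes $p$. So
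\[
\sum_{0<|m|\preceq X}\big|\E_p\,\fc_{p^2}(m)/p^2\big|^2\preceq X/K^3=X^{-3\vartheta}.
\]
Take $\vartheta=\delta_0/6$. By Cauchy--Schwarz, the two Propositions give
\begin{equation}\label{eqn:Z0small}
\cZ(0)\preceq X^{-\delta_0/4}.
\end{equation}

\subsection{Outline}
We prove Lemma \ref{lem:Z0} in \S\ref{sec:Z0}, and the two Propositions in \S\ref{sec:variance} and \S\ref{sec:key}. In \S\ref{sec:thm} we deduce the Theorems from \eqref{eqn:Z0small}.

\section{Proof of Lemma \ref{lem:Z0}}\label{sec:Z0}
Dilating by the rational number $2$ shows that $\frac14\mathsf S$ acts on $X\langle\phi_0,\phi_0'\rangle_{\Phi,Y}$ as $\mathsf T$ does. So we may take $j=0$.

For $g_0\in\SL_2$, the measure $\nu_v'$ multiplies $W_{D,v}(g_0(t_1,1))$ by $\hat\nu_v'(t_1g_0^{-1}e_2)$. The measure $\nu_v''$ multiplies $W_{D,v}((t_1,t_2))$ by $\hat\nu_v''(Dt_2^2)$. At $p\mid2q$, the factors $\Phi_p$ and $\hat\nu_p'$ restrict $g$ to $U\cdot(t,t)$ with $t\in\Z_p^\times$, up to a congruence subgroup fixing the remaining data. Then $\hat\nu_p''$ imposes $D\in\mathcal D_p$. In particular the terms $w=0$ and $D=0$ drop out, and unfolding gives
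\[
X\langle\phi_0,\phi'_0\rangle_{\Phi,Y}=\frac1X\sum_{D\ne0}\int_{U(\A)\backslash G(\A)}W_D(g)\overline{W_D'(g)}\,\Phi_Y(g^{-1}e_1)\,dg.
\]
Inside the integral over $\s$, each term is an Euler product. The factor at $p\notin S$ is $I_p(D)$. For $p\mid2q$ we have $\int\alpha_p\bar\psi_D=1$ when $D\in\Z_p$. So the factor at $p$ is $1_{\mathcal D_p}(D)$ times a volume.

At the real place the Whittaker function of $f_\s$ is
\[
W_{D,\infty}((t,t))=t^{3-s_1-s_2}\int\alpha_\infty\bar\psi_{Dt^2}\qquad(t>0).
\]
The three approximate identities, taken from the narrowest to the widest, localise the integral at $g=(t,t)$ with $Dt^2=1$. Up to a nonzero constant, the real factor is therefore
\[
\Omega(D/X)D^{(s_1+\dots+s_4)/2}+O\big(X^{O(\epsilon)}Q^{-1}(1+|\s|)^{O(1)}(1+|D|/X)^{-10}\big).
\]
The tails are controlled by \eqref{eqn:Wbound} and the rapid decay of $W'_{D,\infty}$ in $t_1/t_2$ and $Dt_2^2$. On our contour, \eqref{eqn:Wbound} and \eqref{eqn:CS} also give
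\begin{equation}\label{eqn:Ibound}
\prod_{p\nmid2q}I_p(D)\ll|qD|^{O(\epsilon)}\prod_i|L(\tfrac12+s_i,\chi_D)|.
\end{equation}
The error term is now summed with \eqref{eqn:HB}. \qed

\section{Proof of Proposition \ref{prop:variance}}\label{sec:variance}
\subsection{Unfolding}
For one triple, $\langle\phi_m,\phi_m'\rangle_{\Phi,Y}$ is the $m$th Fourier coefficient of
\[
C(z)=Y^{-4}\int_{[G]}\sum_{u\in V(\Q)}\Phi_Y(g^{-1}u)\,\phi(n_u(z)g)\overline{\phi'(g)}\,dg,\qquad z\in\A/\Q.
\]
Write $\phi'(g)=\sum_{P(\Q)\backslash G(\Q)}F(\gamma g)$, where $F(g)=\sum_{B(\Q)\backslash P(\Q)}f_{h'}(\gamma g)$. Suppose that $f_{h'}(g)\Phi_Y(g^{-1}u)\ne0$. The supports of $\alpha_v$ and $\Phi_v$ show that, at every place of $S$,
\begin{equation}\label{eqn:transverse}
|\langle e_1,u\rangle|_v\approx\|g^{-1}e_1\|_v\|g^{-1}u\|_v .
\end{equation}
In particular $u\notin\Lambda$. The vectors outside $\Lambda$ form one $P(\Q)$-orbit, and for the rest of this section we put $v=f_2$. Its stabiliser in $P$ is generated by the elements $(t,1)$, $x(b)$ and $n_{e_1}(z)$. Unfolding and integrating over $n_{e_1}$, we get
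\begin{equation}\label{eqn:unfold}
C(z)=Y^{-4}\int\phi_0(n_v(z)g)\overline{F(g)}\,\Phi_Y(g^{-1}v)\,dg,
\end{equation}
where $g$ runs over $G(\A)$ modulo $n_{e_1}(\A)$ and the rational points of the stabiliser.

The integral over $x(b)$ pairs $\phi^w$ with the Fourier coefficient
\begin{equation}\label{eqn:Fr}
F_r(g)=\int_\A f_{h'}(w_1x(b)g)\psi(-rb)\,db,\qquad r=\langle w,v\rangle.
\end{equation}
Here $w_1$ is the Weyl element exchanging $e_1$ and $e_2$. For $r=0$ there is a further term $f_{h'}(g)$, which vanishes by \eqref{eqn:transverse}.

\subsection{The degenerate terms}\label{sec:deg}
Consider the place $2$. After right multiplication by an element which fixes our data, we may assume that $g^{-1}v\in\Q_2e_1$. If the integrand in \eqref{eqn:Fr} is not identically zero, then
\[
g\in n_{e_1}(\Q_2)\,x(\Q_2)\,(a_1,a_2)\,w_1^{-1}w_0N(\Z_2),
\]
and $|a_2|_2$ is determined by $\Phi_2$. The local integral is a Fourier transform of $\alpha_2$, and vanishes unless $ra_1/a_2$ is a unit. Hence $r\neq0$, and $\phi_\Kl$ does not contribute.

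Next consider the terms $D=0$. Let $N'$ be the abelian group generated by $n_{e_1}$, $x$ and $n_v$. We use the rational elements $(t,1)$ and $n_v(z)$ to move $w$ to $e_2$. The contribution to the $m$th Fourier coefficient of $Y^4C(z)$ becomes
\begin{equation}\label{eqn:deg}
\int_{N'(\A)\backslash G(\A)}\int_{\A^2}W_0(n_v(z)g)\overline{F_1(n_v(z')g)}\,\psi(m(z'-z))\,dz\,dz'\,\Phi_Y(g^{-1}v)\,dg .
\end{equation}
By the last paragraph, the component $g_2$ may be taken in a fixed compact set. Then $z_2$ and $z_2'$ are bounded as well, because a Whittaker function of fixed level vanishes at $(t_1,t_2)k$ when $|t_1/t_2|_2$ is large. So we may choose $A$ such that, for $m\in2^{A}\Z_2$, the expression \eqref{eqn:deg} is unchanged when the $2$-adic component of $m$ is divided by $4$.

The constant term $\phi_P$ is a sum of four integrals over $(s_1,s_2)$. On their integrands $(a,a)$ acts by $\gamma\cdot|a|^{3\pm s_1\pm s_2}$. Similarly it acts on the integrand of $\bar F$ by $\bar\gamma\cdot|a|^{3+s_3+s_4}$. Replace $g$ by $(a,a)g$ in \eqref{eqn:deg}, with $a=2\in\Q_2^\times$. This preserves the measure, rescales $z$ and $z'$ by $a^2$, and replaces $\Phi$ by $\mathsf S\Phi$. It follows that, on each of the four parts, $\frac14\mathsf S$ acts as multiplication by $2^{\pm s_1\pm s_2+s_3+s_4}$. By \eqref{eqn:expand}, the terms $D=0$ cancel in $\cZ(m)$.

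Let $C_*(z)$ be the part of \eqref{eqn:unfold} coming from the $\phi_*^w$. By Parseval's identity, it remains to prove that $\|C_*\|_2\preceq X^{-1}$.

\subsection{The generic terms}
Write $g=x(b)\,\eta_y\,g_0\,(t,1)\,k$. Here $\eta_y\in\cH\cap N$ sends $v$ to $v+ye_1$, the number $t=1/H$ is real, and $g_0=(1,a^{-1})n_v(u)$. Thus
\[
g_0^{-1}v=a^{-1}v,\qquad g_0^{-1}e_2=a(e_2+uv).
\]
With $\xi=(n_v(z)g_0)^{-1}w$, we find that
\begin{multline}\label{eqn:Cstar}
C_*(z)=Y^{-4}\int\sum_w\phi_*^w\big(n_v(z)g_0(t,1)k\big)\,\overline{F_{\langle w,v\rangle}(g_0(t,1)k)}\\
\times\int_\A\Phi_Y\big(k^{-1}(a^{-1}v-yt^{-1}e_1)\big)\,\psi\big(y\langle g_0^{-1}e_2,\xi\rangle\big)\,dy\ H^4\,d^\times a\,du\,d^\times t\,dk.
\end{multline}
By \eqref{eqn:transverse}, the angle between $g^{-1}v$ and $g^{-1}\Lambda$ is $\succeq1$ at each place of $S$. Hence $|u|\preceq1$ at these places, $|a|_p\approx1$ for $p\mid 2q$, and $|a|_\infty\approx1/Y$.

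Outside $S$, the idele $a^{-1}$ is a positive integer $\rho$ up to a unit, and $u$ has some denominator $c$. We take $\rho$ and $c$ prime to $2q$. Then $\ell=\rho c\,g_0^{-1}e_2$ is a primitive vector at each $p\notin S$. The integral over $y_p$ restricts $\xi_p$ to the lattice
\[
M_p=\{\xi\in\Z_p^2:\ \langle\ell,\xi\rangle\in\rho c\,\Z_p\}=\Z_p\ell+\Z_p\rho v.
\]
The integral over the other components of $y$ has size $\preceq Y/H$.

The diagonal part of $g_0(t,1)$ with respect to $B$ is $(a_1,a_2)$, where $|a_1|=1/H$ and $|a_2|\approx Y/\rho c$. In \eqref{eqn:Fr} we rescale $b$ by $a_1/a_2$, and sort it by its denominator $l$ outside $S$. This produces $|a_1/a_2|\,\fc_l(r/\rho c)$, times an integral over the components of $b$ at $S$. These components are $\preceq1$ by \eqref{eqn:transverse}. The support of $f_{h'}$ then forces
\[
l\approx H\approx Y/\rho c.
\]
We separate $l$ from the other variables with the Mellin integral which defines $f_{h'}$. The integrand of \eqref{eqn:Cstar}, including the factor $Y^{-4}$, becomes an average of functions $\mathcal B(n_v(z)g_0)$ multiplied by
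\begin{equation}\label{eqn:size}
O^*\big(Y^{-4}\cdot H^4\cdot H^{-2}\cdot Y/H\big)=O^*\big(1/(X\rho c)\big).
\end{equation}
Here
\[
\mathcal B(g_1)=\sum_w\phi_*^w(g_1(t,1)k)\,\omega(g_1^{-1}w)\sum_{\substack{l\approx H\\(l,2q)=1}}\beta_l\,\fc_l\Big(\frac{\langle w,v\rangle}{\rho c}\Big),\qquad|\beta_l|\le1.
\]
The weight $\omega$ is a product of bounded local weights. Outside $S$ it is the indicator of $M_p$. At $2q$ it has denominator and period $Q^{O(1)}$. At infinity it is a Schwartz function of $\xi/H$, with seminorms polynomial in $Q$.

\begin{lem}\label{lem:B}
We have $\int_{\A/\Q}|\mathcal B(n_v(z)g_0)|^2dz\preceq(\rho,c)/c$.
\end{lem}

\begin{proof}
Let $\mathcal K\subset\SL_2(\hat\Z)$ be the product of the stabilisers of the $M_p$ and a congruence subgroup at $2q$ of index $Q^{O(1)}$, chosen so that $\mathcal B$ is right $\mathcal K$-invariant. We average over $\mathcal K$, and apply Sobolev's inequality on a neighbourhood of $1$ in $\SL_2(\R)$. This thickens the orbit to an open set, described by conditions on $g_1^{-1}v$.

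The real component of $g_1^{-1}v$ has length $\approx Y$, and is distributed with density $\preceq Y^{-2}$. Its finite component is uniform on one $\mathcal K$-orbit. The index of $\mathcal K$ is $\approx\rho c$, and the index of its intersection with $n_v(\hat\Z)$ is $\approx\rho/(\rho,c)$. So this orbit has measure $\approx1/(\rho^2c(\rho,c))$. After folding, the integral in the Lemma is bounded by $O(1)$ terms of the form
\begin{equation}\label{eqn:fold}
O^*\Big(\frac{\rho^2c\,(\rho,c)}{Y^2}\Big)\int_{[\SL_2]}\sum_{v'}\Big|\sum_w\alpha_w(g_1)\sum_l\beta_l\,\fc_l\Big(\frac{\langle w,v'\rangle}{\rho c}\Big)\Big|^2dg_1.
\end{equation}
Here $\alpha_w(g_1)$ is a right derivative of $\phi_*^w(g_1(t,1)k)\omega(g_1^{-1}w)$, and does not depend on $v'$.

Both $w$ and $v'$ lie in the rational lattice $M$ determined by the $g_1M_p$ and the denominator at $2q$. It has covolume $\approx\rho c$. Normalised by this covolume, the $w$ lie in a disc of area $\preceq H^2$, up to negligible terms, and the $v'$ lie in a disc of area $\preceq\rho cH^2$. Outside $S$, the vector $v'$ is primitive in $M$, and the content $n_1$ of $w$ in $M$ divides $n(w)$.

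Fix $n=n(w)$. Fix also $n_1$, the contents at $2q$, and $e=(l,n_1)$, for which there are $\preceq1$ choices. We have $\fc_l(n_1r)=\frac{\varphi(l)}{\varphi(l/e)}\fc_{l/e}(r)$. By Lemma \ref{lem:sieve}, the operator from $w$ to $v'$ has norm
\[
\preceq e\Big(\frac{H^2}{e^2}+\frac{H^2}{n_1^2}\Big)^{1/2}(\rho cH^2)^{1/2}\preceq(\rho c)^{1/2}H^2.
\]
The quotients $\Z_p^2/M_p$ are cyclic. So, as $g_1$ varies under $\SL_2(\hat\Z)$, a vector of content $n$ lies in $M$ with probability $\le(n,\rho c)/\rho c$. Lemma \ref{lem:packet}(4) gives
\[
\int_{[\SL_2]}\sum_{n(w)=n}|\alpha_w(g_1)|^2dg_1\preceq\frac{(n,\rho c)}{\rho c\,n^2H^2}.
\]
We sum over $n\preceq H^2$ with Minkowski's inequality. The integral in \eqref{eqn:fold} is then $\preceq H^2\approx Y^2/(\rho c)^2$, and the Lemma follows.
\end{proof}

The finite part of $u$ ranges over a set of measure $\preceq c$, and we need some cancellation in this integral. Let $c_1$ be the product of the primes with $p\,\|\,c$ and $p\nmid\rho$. For $p\mid c_1$, the lattice $M_p$ does not depend on $u_p$, and $n_v(z)g_0$ depends on it only through a translation of $z$. The function $F_r$ is genuine and spherical at $p$, so it depends on $u_p\in p^{-1}\Z_p^\times$ only through the factor $\left(\frac{pu_p}p\right)$. Thus the integral over $u_p$ multiplies each Fourier coefficient in $z$ by a Gauss sum, of modulus at most $\sqrt p$.

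Combining this with \eqref{eqn:size} and Lemma \ref{lem:B}, we get
\[
\|C_*\|_2\preceq\frac1X\sum_{\rho c\preceq Y}\frac{(\rho,c)^{1/2}}{\rho\,(cc_1)^{1/2}}\preceq\frac1X,
\]
since each Euler factor of the sum is $1+O(1/p)$. \qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}
On the support of $\mathsf S^j\Phi_2$, the condition $m\in2^A\Z_2$ is imposed by averaging $\phi$ on the right over $n_{e_1}(2^{-A-2j}\Z_2)$. We absorb this average into $\nu$, and may then ignore the condition.

\subsection{Hecke operators}
Let $p\notin S$ and $L=\Z_p^4$. Call a self-dual lattice $L'=\gamma L$ a \emph{$p^j$-neighbour} of $L$ if $p^j(L+L')=\Z_px+p^jL$ for a primitive vector $x$. The line through $x$ modulo $p^j$ is its \emph{direction}. There are $p^j$ neighbours in each direction. The $p^2$-neighbours in the direction $e_1$ are
\begin{equation}\label{eqn:nbrs}
n_{e_1}(b/p^2)L,\qquad(p^{-1},1)\,n_{e_1}(b/p)L,\qquad(p^{-2},1)L,
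\end{equation}
with $b$ a unit. In these lattices $e_1$ has content $1$, $p$ and $p^2$ respectively.

Let $\kappa$ be the phase of the spherical matrix coefficient of the Weil representation of $G(\Q_p)$. Then $[L']\phi(g)=\overline{\kappa(\gamma)}\phi(g\gamma)$ depends only on $L'$. Evaluating a quadratic Gauss sum shows that $\kappa=1$ on the first type in \eqref{eqn:nbrs}. On the second type, $\kappa$ is a constant times $\left(\frac bp\right)$.

A $p^2$-neighbour contains $e_1$ exactly when its direction is orthogonal to $e_1$ modulo $p^2$. Hence those in which $e_1$ is primitive are of two kinds.
\begin{itemize}
\item The direction is not $e_1$ modulo $p$. These $p^6+p^5$ lattices form the orbit $J(\Z_p)(1,p^2)L$.
\item The lattice is $n_{e_1+p\xi}(b/p^2)L$, with $\xi\in V_0(\mathbb F_p)$ and $b$ a unit modulo $p^2$.
\end{itemize}
Let $\cT_p$ and $\cS_p$ be the sums of $[L']$ over the two kinds. They act on the $J(\Z_p)$-invariant vectors of $L^2([J])$.

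If $\sigma$ is unramified at $p$ with adjoint parameters $\alpha_p,1,\alpha_p^{-1}$, put $\lambda_j(p)=\sum_{|i|\le j}\alpha_p^i$. Classically this is $\lambda_\sigma(p^{2j})$. Suppose that $p\nmid m$. The invariant vectors of $\sigma_p\otimes\omega_m$ are products of spherical vectors. By Macdonald's formula, their matrix coefficient at $(1,p^i)$, for $i\geq1$, is
\begin{equation}\label{eqn:Macdonald}
\Big(\frac mp\Big)^ip^{-3i/2}\,\frac{\lambda_i(p)-\lambda_{i-1}(p)/p}{1+1/p}.
\end{equation}
This holds up to a phase independent of $m$ and $\sigma$, and the phase is $\kappa$ when $i$ is even.

\begin{lem}\label{lem:Hecke}
Let $\sigma$ be nontrivial.
\begin{enumerate}
\item If $p\nmid m$, then $\cS_p=0$ and $\cT_p=p^3\lambda_2(p)-p^2\lambda_1(p)$ on $\sigma\otimes\omega_m$.
\item If $p\,\|\,m$, then both operators have norm $\ll p^{4-1/16+\epsilon}$ on $\sigma\otimes\omega_m$.
\item The operator $\cS_p$ multiplies $\phi^w$ by $(p^4-p^3)1_{p\mid n(w)}$.
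\item On $W_D$, the operator $\cT_p$ is the sum of multiplication by $p^2\fc_{p^2}(D/n(w)^2)$ and four operators of norm $\ll p^4$, each of which changes the power of $p$ in $n(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
The lattices of the second kind are permuted by $n_{e_1}(1/p)$, so $\cS_p=0$ unless $p\mid m$. When $p\mid m$, the operator $\cS_p$ is $\fc_{p^2}(m)$ times the sum of the $p^2$ Heisenberg translations by $\xi/p$. This proves all the claims about $\cS_p$. The formula for $\cT_p$ in (1) follows from \eqref{eqn:Macdonald}.

Let $p\,\|\,m$. In the Schr\"odinger model, an invariant unit vector is $x=\sum_{a\bmod p}x_a\otimes1_{a/p+\Z_p}$. For two such vectors, the matrix coefficient at $(1,p^{-2})$ has modulus
\[
p^{-1}\Big|\Big\langle\sigma((1,p^{-2}))\sum_ax_a,\ x_0'\Big\rangle\Big|.
\]
The constituents of the finite Weil representation have dimension $(p\pm1)/2$. So Schur orthogonality gives $\|\sum_ax_a\|\ll1$ and $\|x_0'\|\ll p^{-1/2}$. Both vectors generate spaces of dimension at most $p$ under $\SL_2(\Z_p)$. For unit vectors of this kind the matrix coefficient is $\ll p\cdot p^{-2+7/16+\epsilon}$. This is the standard decay estimate \cite[\S9]{V}, with the exponent $7/64$ towards the Ramanujan conjecture \cite{Kim,BB}. Multiplying by $p^6+p^5$ gives (2).

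For (4), sort the cosets by their Iwasawa component $(1,p^i)$, where $|i|\le2$. Those with $i=0$ are $\eta\,n_{e_2}(b/p^2)$, with $b$ a unit and $p^2$ choices of $\eta\in\cH(\Z_p)$. They give the stated multiplier. For $i\ne0$ there are at most $p^{4+i}$ cosets, and the corresponding shift of $W_D$ has norm $p^{-i}$.
\end{proof}

\subsection{Poisson summation}
For $K<p\le2K$ and one triple, define
\[
\mathcal R_p=\frac1{p^2Y^4}\int_{[G]}\sum_{L'}[L']\phi(g)\,\overline{\phi'(g)}\sum_{\substack{v\in V(\Q)\\ g_p^{-1}v\in p^2(L+L')}}\Phi_Y(g^{-1}v)\,dg,
\]
where $L'$ runs over the $p^2$-neighbours. We evaluate this in two ways. When an operator at $p$ appears inside $\langle\cdot,\cdot\rangle_{\Psi,R}$, we restrict to those $g$ with $g_p^{-1}e_1$ primitive, and take $g_p\in J(\Q_p)$.

\begin{lem}\label{lem:direct}
We have $\mathcal R_p=p^{-2}\sum_m\fc_{p^2}(m)\langle\phi_m,\phi_m'\rangle_{\Phi,Y}+O^*(p^{-3})$.
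\end{lem}

\begin{proof}
We sort the terms by the pair of contents of $g_p^{-1}v$ in $L$ and in $L'$. Since $Y/p^2\le X^{-1/6}$, Lemma \ref{lem:packet}(1) shows that each content is $1$ or $p$.

The pair $(1,1)$ gives the first type in \eqref{eqn:nbrs}. This is the stated sum, restricted to primitive $g_p^{-1}v$. Removing the restriction costs $O^*(p^{-4})$, because only multiples $m$ of $p^2$ occur for imprimitive vectors.

The pair $(p,p)$ gives $p^{-6}\langle\cS_p\phi,\phi'\rangle_{\Phi,Y/p}$. At this scale $m$ and $n(w)$ are $\preceq X/p^2\le pX^{-3\vartheta}$, so they are prime to $p$ unless they vanish. By Lemmas \ref{lem:Hecke} and \ref{lem:mass}, only $\phi_\Kl$ contributes, and it gives $O^*(p^{-2}(Y/p)^{-3})=O^*(p^{-3})$.

The pair $(1,p)$ gives the second type in \eqref{eqn:nbrs}. Translate on the left by the rational element $(p,1)$. Up to a phase, we obtain
\[
p^{-2}\big\langle\mathcal G\phi,\ [(p,1)L]\phi'\big\rangle_{\Phi,Y/p},
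\]
where $\mathcal G$ multiplies $\phi_m$ by $\sqrt p\left(\frac mp\right)$. We may average the second argument over $\cH(\Z_p)$. It becomes $p^{-4}$ times the sum over the $p^4$ many $p$-neighbours which do not contain $e_1$. We write this sum as $T_p\phi'$ minus the remaining terms, where $T_p$ is the sum over all $p$-neighbours.

By temperedness, $\|T_p\phi'\|_2\preceq p^2$. On the support of $T_p\phi'$ the number of vectors counted is $\preceq p(Y/p)^4$. Hence $\|T_p\phi'\|_{Y/p}\preceq p^{5/2}$. The remaining neighbours are as follows.
\begin{itemize}
\item The $p^3+p^2$ lattices in $J(\Z_p)(1,p)L$. For $p\nmid m$ their sum has norm $\ll p^{5/2}$, since $\omega_m$ contributes a factor $p^{-1/2}$.
\item The $p-1$ lattices $n_{e_1}(b/p)L$, whose sum has norm at most $p$.
\item The lattice $(p^{-1},1)L$, which contributes nothing by Lemma \ref{lem:packet}(1).
\end{itemize}
The total is $\preceq p^{-2}\cdot p^{1/2}\cdot p^{-4}\cdot p^{5/2}=p^{-3}$. The pair $(p,1)$ is the same with $\phi$ and $\phi'$ exchanged.
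\end{proof}

Now apply Poisson summation in $v$. The lattice $p^2(L+L')$ has volume $p^{-6}$, and its dual is $p^{-2}(L\cap L')$. We write the dual variable as $u/p^2$, and put
\[
R=p^2/Y\asymp X^{1/6+2\vartheta}.
\]
The finite components of $\hat\Phi$ are invariant under scaling by units. The term $u=0$ is $O^*(p^{-4})$, by temperedness. Since $R/p\ll X^{-1/8}$, the other $u$ may be taken primitive in both $L$ and $L'$. Therefore
\begin{equation}\label{eqn:dual}
X\mathcal R_p=X^{-1}\big\langle(\cT_p+\cS_p)\phi,\phi'\big\rangle_{\hat\Phi,R}+O^*(Xp^{-4}).
\end{equation}
The error in Lemma \ref{lem:direct} contributes $O^*(X^{-3\vartheta})$ to Proposition \ref{prop:key}. It remains to bound \eqref{eqn:dual}, summed over the triples and averaged over $p$.

\subsection{The dual terms with $m=0$}
Note that $p^4/X=R^2$. By Lemma \ref{lem:packet}(2), both operators have norm $\ll p^4$ on $\phi_\Kl$. As in Lemma \ref{lem:mass}, this part of \eqref{eqn:dual} is $\preceq R^{-1}$.

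For $w\ne0$ we use parts (3) and (4) of Lemma \ref{lem:Hecke}. One term is multiplication by $p^4-p^3$ on the part $D=0$. In every other term, one of the two arguments is restricted to $p\mid n(w)$ or to $p\mid D\ne0$. For given $n(w)$ and $D$, this holds for $O(1)$ primes $p$. By Cauchy--Schwarz and Lemma \ref{lem:mass}, these terms have average $\preceq K^{-1/2}$.

The remaining term is $(1-1/p)R^{-2}$ times
\[
\int_{P(\Q)N(\A)\backslash G(\A)}\phi_P\overline{\phi_P'}\sum_{0\ne u\in\Lambda(\Q)}\hat\Phi_R(g^{-1}u)\,dg-\int_{B(\Q)U(\A)\backslash G(\A)}\phi_B\overline{\phi_B'}\sum_{u\in\Q^\times e_1}\hat\Phi_R(g^{-1}u)\,dg.
\]
The second integral is $O^*(R)$. In the first, the lattice has minimum $\succeq1$, so the sum is $\int_{\Lambda(\A)}\hat\Phi_R(g^{-1}u)\,du+O^*(R)$. This main term is invariant under $\SL(\Lambda)$, and we integrate over $[\SL(\Lambda)]$ first.

Suitably normalised, the Casimir operator of $\SL(\Lambda)$ multiplies the four parts of $\phi_P$ by $(s_1\pm s_2)^2$. It multiplies those of $\overline{\phi_P'}$ by $(s_3\pm s_4)^2$. The operator is self-adjoint, and each difference $(s_1\pm s_2)^2-(s_3\pm s_4)^2$ divides $\Delta$. So the main term vanishes when summed over the triples with a given $j$.

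Altogether the terms $m=0$ contribute $O^*(R^{-1}+K^{-1/2})=O^*(X^{-1/6})$.

\subsection{The dual terms with $m\ne0$}
Let $\mu$ be the spectral measure on pairs $(m,\sigma)$, with $m\neq0$, attached to $\|\phi\|_{R_0}^2+\|\phi'\|_{R_0}^2$, where $R_0=K^2/Y$. It has mass $\preceq1$, and the trivial $\sigma$ does not occur. The representation $\sigma$ is unramified outside $2qm$. By smoothness, and up to a negligible error, its level and archimedean parameter are $X^{O(1)}$, and $m\preceq R_0^2$. In particular $p^2\nmid m$.

Each $m$ is divisible by $O(1)$ of the primes $p$. So Lemma \ref{lem:Hecke}(2) bounds the contribution of $p\mid m$ by $O^*(X^{3\vartheta}K^{-1/16})$. The term $p^2\lambda_1(p)$ is smaller. We remove the smooth dependence of $p^3$ and $R$ on $p$ by partial summation. Proposition \ref{prop:key} then follows from the estimate
\begin{equation}\label{eqn:cancel}
\int\sup_{K<y\le2K}\Big|\frac1K\sum_{\substack{K<p\le y\\ p\nmid m}}\lambda_2(p)\Big|\,d\mu\preceq X^{-\delta_0}.
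\end{equation}

To prove it, we first show that $\mu$ is equidistributed at small primes. Let $P_0=X^{c_0}$, where $c_0$ is a small absolute constant. Let $\mathcal P$ be the set of primes in $(P_0,2P_0]$. We may assume that $Q<P_0$.

\begin{lem}\label{lem:ST}
For $p\in\mathcal P$, let $\pi_p$ be a linear combination of $\lambda_1(p),\dots,\lambda_{30}(p)$ with bounded coefficients independent of $(m,\sigma)$. Then
\[
\int\Big|\frac1{|\mathcal P|}\sum_{p\in\mathcal P,\ p\nmid m}\pi_p\Big|^2d\mu\preceq P_0^{-1}.
\]
\end{lem}

\begin{proof}
By \eqref{eqn:Macdonald}, the function $1_{p\nmid m}\lambda_j(p)$ is the eigenvalue of a measure on $J(\Q_p)$. This measure is a combination, with coefficients $O(p^{i-j})$ for $0\le i\le j$, of measures of mass $p^{3i/2}$ on $J(\Z_p)(1,p^i)J(\Z_p)$. Each is convolved with a central measure producing $1_{p\nmid m}\left(\frac mp\right)^i$. For even $i$ the central measure has mass $O(1)$. For odd $i$ it has mass $O(\sqrt p)$ and is supported on $n_{e_1}(p^{-1}\Z_p^\times)$.

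Consider such a measure at one prime, or the product of two at distinct primes. Fold $\langle\cdot,\cdot\rangle_{\Psi,R_0}$ into an integral over $[G]$ of a sum over vectors $u$. The operator depends on $u$ only modulo an integer of size $P_0^{O(1)}\le R_0^{1/2}$. By Poisson summation and Lemma \ref{lem:packet}(1), we may replace it by its average over $u$. What remains is an integral of ordinary matrix coefficients of $\phi$ or $\phi'$ in $L^2([G])$.

By temperedness, the matrix coefficient on the double coset of $(p^a,p^b)$ is $\preceq p^{-2a-b}$, for bounded $a\ge b\ge0$. The bound for two primes is the product. Hence, for $p\ne p'$ and bounded $j,j'$,
\[
\int_{p\nmid m}\lambda_j(p)\,d\mu\preceq1,\qquad\int_{(m,pp')=1}\lambda_j(p)\lambda_{j'}(p')\,d\mu\preceq P_0^{-(j+j')/2}.
\]
Expand the square, and use the Hecke relations for the diagonal terms.
\end{proof}

By Kim \cite{Kim} and Kim and Shahidi \cite{KSh}, the numbers $\lambda_2(p)$ are the coefficients of an isobaric representation of $\mathrm{GL}_5$, with unitary cuspidal constituents $\Pi$. For Eisenstein $\sigma$ the constituents are characters. Those of degree at least two have central characters of finite order. All have conductor $X^{O(1)}$. Li's bound for Rankin--Selberg $L$-functions at the edge of the critical strip \cite{Li2} gives
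\begin{equation}\label{eqn:RS}
\sum_{p\le y,\ p\nmid2qm}|\lambda_\Pi(p)|^2\ll yX^\epsilon\qquad(y\le X).
\end{equation}
So the integrand in \eqref{eqn:cancel} is always $\preceq1$.

Let $\delta_1>0$ be small. Call $\Pi$ \emph{exceptional} if $L(s,\Pi)$ has a zero or pole with $\tRe s\ge1-\delta_1$ and $|\tIm s|\le X^{\delta_1}$. For other $\Pi$, the smoothed explicit formula gives
\[
\sum_{p\le y,\ p\nmid 2qm}\lambda_\Pi(p)\ll yX^{-\delta_0}\qquad(P_0\le y\le X),
\]
for some $\delta_0>0$ depending on $c_0$ and $\delta_1$. Here \eqref{eqn:RS} removes the smoothing. The bound $p^{7/16}$ for the Satake parameters disposes of prime powers and of the omitted primes. It therefore suffices to bound the measure of those $\sigma$ which have an exceptional constituent.

Theorem 1.2 of Thorner and Zaman \cite{TZ} concerns all normalised cuspidal representations of $\mathrm{GL}_n$ with analytic conductor at most $C$. It states that their $L$-functions have altogether $\ll(CT)^{10^7n^4\delta_1}$ zeros with $\tRe s>1-\delta_1$ and $|\tIm s|\le T$. Hence there is a list of $X^{O(\delta_1)}$ representations with the following property. It contains every exceptional $\Pi$ of degree at least two. Every exceptional character is the twist of a member by $|\cdot|^{it}$, with $|t|\le X^{-\delta_1}$.

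For $\Pi$ in the list, let $\mathcal P_\Pi=\mathcal P$ if $\Pi$ has degree at least two. If $\Pi$ is a character, let $\mathcal P_\Pi=\{p\in\mathcal P:|\Pi(p)-1|>1/10\}$. Ramified primes are omitted. There are two cases.

\emph{Some exceptional constituent has $|\mathcal P_\Pi|\ge|\mathcal P|/10$.} The Satake parameters of a constituent form a submultiset of $\{\alpha_p^{\pm2},\alpha_p^{\pm1},1\}$. So for $p\in\mathcal P_\Pi$ with $p\nmid m$, one of them is $\alpha_p^{\pm1}$ or $\alpha_p^{\pm2}$. Thus $\lambda_1(p)$ is one of at most $15$ numbers $a$ determined by $\Pi$ and $p$, up to $o(1)$ when $\Pi$ is a character. Normalise $\prod_a|\lambda_1(p)-a|^2$ to have Sato--Tate mean one, and subtract $1$. This defines $\pi_p$ for $p\in\mathcal P_\Pi$, and we put $\pi_p=0$ for other $p$. The average in Lemma \ref{lem:ST} is then at most $-1/10+o(1)$. Summing over the list, we see that these $\sigma$ have measure $\preceq X^{O(\delta_1)}P_0^{-1}$.

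\emph{Every exceptional constituent has $|\mathcal P_\Pi|<|\mathcal P|/10$.} Each of them is a character, whose average over $\mathcal P$ has real part at least $0.7$. The other constituents have average $o(1)$. So $\lambda_2(p)$ has average at least $1/2$. By Lemma \ref{lem:ST}, these $\sigma$ have measure $\preceq P_0^{-1}$.

Choosing $\delta_1$ small in terms of $c_0$, and reducing $\delta_0$ if necessary, we obtain \eqref{eqn:cancel}. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:shift}}\label{sec:thm}
In this section $\delta$ is a positive absolute constant which may decrease from line to line.

\subsection{Sieving}
Let $\cF_q$ be defined like $\cF_{\mathcal D}$, but with the product of $I_p(D)$ over all odd $p$. Its sum runs over the $D$ with $D/8$ odd and $p^2\nmid D$ for $p\mid q$. For $p\mid q$ and $D\in\mathcal D_p$, the factor $I_p(D)$ is a fixed Laurent polynomial in the $p^{s_i}$, by \eqref{eqn:CS}. We absorb its monomials into the $y_i$ and sum over the classes $\mathcal D_p$. Lemma \ref{lem:Z0} and \eqref{eqn:Z0small} give
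\[
\mathcal L_y(\cF_q)\ll X^\epsilon q^{O(1)}\big(Q^{-1}+Q^{O(1)}X^{-\delta_0/4}\big)\qquad(Q^{-1}\le y_i\le Q).
\]
We detect squarefree $D/8$ by the sum of $\mu(k)1_{k^2\mid D}$ over odd $k$, where now $\mu$ is the M\"obius function. We have
\[
1_{k^2\mid D}=\sum_{q\mid k}\mu(q)\prod_{p\mid q}1_{p^2\nmid D}.
\]
By \eqref{eqn:Ibound} and \eqref{eqn:HB}, the terms $k>k_0$ contribute $O(X^\epsilon/k_0)$. Take $Q$ to be a small power of $X$, and $k_0$ a small power of $Q$. Moving the contour to the imaginary axes, we obtain
\begin{equation}\label{eqn:weak}
\int_{\tRe\s=0}\frac{H_y(\s)}{\mathfrak z(\s)}\,\mathsf P\cF(\s;X)\,d\s\ll X^{-\delta}\qquad(|\log y_i|\le\delta\log X).
\end{equation}
Here $\mathfrak z(\s)$ is the product of the eight zeta functions arising from \eqref{eqn:CS}, without their factors at $2$, and
\[
\cF(\s;X)=\frac1X\sumstar_d\Omega\Big(\frac{8d}X\Big)\prod_i(8d)^{s_i/2}L(\tfrac12+s_i,\chi_{8d}).
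\]
For arbitrary $y$, the integral in \eqref{eqn:weak} is $\ll X^\epsilon$ by \eqref{eqn:HB}.

\subsection{Removing the integral}
Let $X\mathcal E(\s;X)$ be the difference between the left side of \eqref{eqn:shift} and its main term. It is holomorphic for $|\tRe s_i|<1/4$, and even in each $s_i$.

We use Theorem 1.3 of \v Cech \cite{Cech}, the main theorem of that paper, which is unconditional for four factors. For small positive $\tRe s_i$, it continues the series
\[
\sumstar_dd^{-w}\prod_iL(\tfrac12+s_i,\chi_{8d})
\]
to the region $\tRe(2w+\sum_is_i)>2$, with polynomial growth. Its poles there, and their residues, are those which correspond to the terms of \eqref{eqn:shift}. Take the $\tRe s_i$ distinct and slightly larger than $1/100$. A contour shift collects the terms with at most one $\varepsilon_i=-1$, and the other terms are $O(X^{1+\epsilon})$. By evenness and convexity,
\begin{equation}\label{eqn:tube}
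\mathcal E(\s;X)\ll X^\epsilon\qquad(|\tRe s_i|\le1/100,\ X\ge1).
\end{equation}

The operator $\mathsf P$ annihilates each $X^{\ee\cdot\s/2}$. So multiplying the integrand of \eqref{eqn:weak} by
\[
\Delta(\s)\,\mathfrak z(\s)\prod_i\pi^{-s_i/2}\Gamma(\tfrac14+\tfrac{s_i}2)
\]
turns it into $\mathcal A(\s)\prod_iy_i^{s_i}$, where
\[
\mathcal A(\s)=\Delta(\s)^2\prod_ih_0(s_i)\cdot\mathsf P\mathcal E(\s;X).
\]
The multiplier is holomorphic and rapidly decreasing for $|\tRe s_i|\le1/4$. It therefore acts as convolution in $\log y$ with an exponentially decaying kernel. Hence $\int\mathcal A(\s)\prod y_i^{s_i}d\s\ll X^{-\delta}$ for $|\log y_i|\le\delta\log X$. By \eqref{eqn:tube}, the same integral is $\ll X^\epsilon\exp(-\frac1{100}\sum|\log y_i|)$ for all $y$.

Fourier inversion now gives $\mathcal A(\s)\ll X^{-\delta}$ for $\tRe\s=0$. By \eqref{eqn:tube} and convexity, the same holds for $|\tRe s_i|\le1/200$.

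\subsection{Conclusion}
Choose a small closed ball in this region on which $\Delta(\s)\prod h_0(s_i)$ and all the $\tRe(\ee\cdot\s)$ are nonzero. On this ball $\mathsf P\mathcal E\ll X^{-\delta}$.

Suppose that $a(X)\ll X^\epsilon$ and $a(4X)-\lambda a(X)\ll X^{-\delta}$ for $X\geq1$, where $|\lambda|\ne1$. Then $a(X)$ decays like a power of $X$. To see this, iterate towards infinity if $|\lambda|>1$, and towards $1$ if $|\lambda|<1$. Applying this to the sixteen factors of $\mathsf P$, we get $\mathcal E(\s;X)\ll X^{-\delta}$ on the ball. By \eqref{eqn:tube} and the two constants theorem, such a bound also holds for $|s_i|\le1/200$. This proves Theorem \ref{thm:shift}.

At $\s=0$, the main term of \eqref{eqn:shift} is $\Gamma(1/4)^4\int\Omega(x/X)\,d(xP_4(\log x))$; this is the definition of $P_4$ in \cite{CFKRS}. The exponent $\delta$ does not depend on $\Omega$. By the uniform boundedness principle, the implied constant is therefore bounded by a fixed Sobolev norm of $\Omega$. Since $L(1/2,\chi_{8d})^4\ge0$, we may approximate the indicator of $[2/3,4/3]$ from above and below by smooth functions. We take their transitions to have length $X^{-\delta'}$, with $\delta'$ small. Summing over dyadic intervals gives Theorem \ref{thm:main}. \qed

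\end{document}
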